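\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\kk{\Bbbk}
\def\V{{\mathbf V}}
\def\AN{{\mathbf{AN}_2}}
\def\S{{\mathfrak S}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fn{{\mathfrak n}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\ad{\operatorname{ad}}
\def\gr{\operatorname{gr}}
\def\Sym{\operatorname{Sym}}
\def\sgn{\operatorname{sgn}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Lie varieties of exponential growth]{Exponential growth of multilinear parts of relatively free Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
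Let $\V$ be a variety of Lie algebras over a field of characteristic zero, and let $c_n(\V)$ be the dimension of the multilinear part of degree $n$ of its free algebra. We prove that $c_n(\V)$ is exponentially bounded if and only if $\V$ does not contain Volichenko's variety $\AN$. Thus $\AN$ is the only minimal variety of overexponential growth. We also deduce that every Lie algebra with a standard identity has exponentially bounded codimensions.
\end{abstract}
\maketitle

\section{Introduction}
Fix a field $\kk$ of characteristic zero. A {\it variety} of Lie algebras is the class of all Lie algebras over $\kk$ that satisfy a given set of identities. The {\it multilinear part} $P_n(\V)$ of a variety $\V$ is the span, in the free algebra of $\V$, of the monomials of degree one in each of $x_1,\dots,x_n$. Its dimension $c_n(\V)$ is the $n$th {\it codimension} of $\V$. For brevity we call $\V$ {\it tame} if $c_n(\V)\le a^n$ for some $a$ and all $n$, and {\it wild} otherwise. Long brackets are left-normed, so that $[x,y,z]=[[x,y],z]$.

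By Regev's theorem \cite{regev}, any nontrivial identity of associative algebras forces an exponential bound on the codimensions. This is false for Lie algebras. Volichenko \cite{vol} showed that the variety $\AN$ defined by
\[ [[x_1,x_2,x_3],[x_4,x_5,x_6]]=0 \]
is wild, although all of its proper subvarieties are tame. His example raises the problem of deciding which Lie identities do force an exponential bound. In particular, is $\AN$ the only minimal wild variety, and does the {\it standard identity}
\begin{equation}\label{st}
\sum_{\sigma\in\S_n}\sgn(\sigma)\,[x_0,x_{\sigma(1)},\dots,x_{\sigma(n)}]=0
\end{equation}
define a tame variety for every $n$? Our two main theorems answer these questions.

\begin{thm}\label{main1}
For any variety $\V$ of Lie algebras over $\kk$, the following are equivalent.
\begin{itemize}
\item[(a)] $\V$ is tame.
\item[(b)] $\V$ does not contain $\AN$.
\item[(c)] For some $m$ and some $\alpha_\sigma\in\kk$, not all zero, $\V$ satisfies
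\[ \sum_{\sigma\in\S_m}\alpha_\sigma\,[x,[y_1,z_{\sigma(1)}],\dots,[y_m,z_{\sigma(m)}]]=0. \]
\end{itemize}
\end{thm}

\begin{thm}\label{main2}
For every $n$, the variety defined by \eqref{st} is tame.
\end{thm}

Both theorems reduce quickly to the implication (b)$\Rightarrow$(a) (Example \ref{heis}), so we concentrate on that implication. The idea is to take a minimal counterexample and construct on its multilinear part a linear functional that is nonzero on only exponentially many left-normed monomials. The translates of this functional then span too large a space.

The paper is arranged as follows. In Section 2, we fix conventions and relate Young diagrams with short rows and columns to subalgebras of finite codimension. In Section 3, we prove that every wild variety contains a minimal one (Proposition \ref{minimal}). In Section 4, we derive two identities from condition (b). Sections 5 and 6 study a minimal counterexample: we first control the ideals that satisfy an additional identity (Corollary \ref{nilp}), and then produce an algebra whose tensor square satisfies an identity. In Section 7, we use this algebra to build the functional. Section 8 contains some consequences and questions.

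Finally, we describe the earlier work. Many classes of Lie algebras are known to generate tame varieties, among them finite-dimensional algebras, algebras with nilpotent derived algebra and algebras of vector fields in finitely many variables; see \cite{gz,mis,raz}. Petrogradsky studied the subvarieties of $\AN$ and of some other solvable varieties \cite{pet99}, and introduced a scale for overexponential growth; see \cite{pet22}. Dotsenko, Petukhov, Wang and Zhang \cite{dpwz} recently proved that \eqref{st} with $n=4$ generates the identities of vector fields on the line, which gives that case of Theorem \ref{main2}. To our knowledge, neither theorem was known in general. The connection between exponential growth and subalgebras of finite codimension is due to Razmyslov \cite{raz}, and our use of superalgebras to pass from nil elements to nilpotent ideals follows Kemer \cite{kemer} and Zelmanov \cite{zel}.

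\section{Superalgebras and short polynomials}

We begin with the easy parts of the main theorems.

\begin{ex}\label{heis}
The operators $1$, $t_i$ and $\partial_i$ on $\kk[t_1,t_2,\dots]$ span a nilpotent Lie algebra of class two. Its semidirect product $H$ with the abelian ideal $\kk[t_1,t_2,\dots]$ lies in $\AN$. An identity as in (c) fails in $H$: if $\alpha_\sigma\ne0$, take $y_i=\partial_i$, $z_{\sigma(i)}=t_i$, and let $x$ be the polynomial $1$. Hence (c) implies (b). Also, (a) implies (c), because $m!>c_{2m+1}(\V)$ for large $m$.

The identity \eqref{st} implies the standard identities of all higher degrees. The alternating sum of the products of $\partial_1,t_1,\dots,\partial_m,t_m$ in all orders is the scalar $m!$, so \eqref{st} fails in $H$. Therefore Theorem \ref{main2} follows from Theorem \ref{main1}.
\end{ex}

Conditions (a) and (b) are unchanged by extension of scalars. From now on, $\kk$ is algebraically closed and uncountable. Let $F$ be the free Lie algebra of countable rank. We write $\fg^j$ for the terms of the lower central series of $\fg$, with $\fg^1=\fg$. We use the following three results.

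\begin{thm}[Zelmanov \cite{zel}]\label{engel}
A variety that satisfies the linearized Engel identity $\sum_{\sigma\in\S_m}[x_0,x_{\sigma(1)},\dots,x_{\sigma(m)}]=0$ is nilpotent.
\end{thm}

\begin{thm}[Grishkov \cite{gri}, Razmyslov \cite{raz}]\label{entire}
If $\V$ satisfies a nontrivial identity, then $(c_n(\V)/n!)^{1/n}\to0$.
\end{thm}

\begin{thm}[Shmelkin \cite{shm}]\label{magnus}
Let $Q$ be an ideal of $F$, and let $g\in F$ be multilinear in $x_1,\dots,x_n$. Write $g=a_i\cdot x_i$, where $a_i\in U(F)$ is multilinear in the other variables and acts by the adjoint representation. If all $a_i$ lie in $QU(F)$, then $g\in[Q,Q]$.
\end{thm}

We also use {\it elimination}, which is a consequence of the Jacobi identity. A Lie monomial that is multilinear in $y_1,\dots,y_k$, with $k\ge1$, is a linear combination of monomials $G(a_1y_1,\dots,a_ky_k)$, where $G$ is a multilinear Lie monomial and the $a_i$ are words in the adjoint operators of the other variables.

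\subsection{Conventions}
An {\it algebra} will mean a Lie superalgebra. It lies in $\V$ if it satisfies the multilinear identities of $\V$, evaluated by the Koszul sign rule. Subalgebras and ideals are graded, and elements, operators and functionals are homogeneous. Each variable of a multilinear map ranges over elements of one parity at a time, and we omit the signs that depend only on these parities. Replacing a set of variables of a multilinear polynomial by one even (respectively odd) free generator is equivalent to symmetrizing (respectively alternating) it in these variables.

A {\it verbal ideal} $I$ of a relatively free Lie algebra is an ideal stable under all endomorphisms. The values of its multilinear elements on $\fg$ span an ideal $I(\fg)$. We denote by $A(\fg)$ the unital associative algebra generated by $\ad\fg$, and by $A_q(\fg)$ the span of the products of at most $q$ operators from $\ad\fg$.

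\begin{defn}
An {\it S-polynomial} is a multilinear element of the symmetric algebra $\Sym(F)$. Its values on $\fg$ lie in the supersymmetric algebra $\Sym(\fg)$. A {\it matching polynomial} of degree $2m$ is a nonzero S-polynomial that is a linear combination of products $[x_{i_1},x_{j_1}]\cdots[x_{i_m},x_{j_m}]$. (These are the customary polynomials of Farkas \cite{farkas}.)

An even functional $\phi$ on $\fg$ extends to a homomorphism $\Sym(\fg)\to\kk$. It {\it annihilates} an S-polynomial if it vanishes on all of its values. The {\it rank} of a functional $\phi$ is the codimension of the subalgebra $\{z\mid\phi([z,\fg])=0\}$.
\end{defn}

\begin{defn}
A Young diagram with $n$ boxes is {\it $\eps$-short} if all its rows and columns have length at most $\eps n$. A multilinear polynomial of degree $n$ is {\it $\eps$-short} if only $\eps$-short diagrams occur in the $\S_n$-module it generates.
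\end{defn}

\begin{lem}\label{rank}
For every $r$ there is $\eps>0$ for which {\rm (i)} and {\rm (ii)} hold in every algebra.
\begin{itemize}
\item[(i)] A subalgebra of codimension at most $r$ contains all values of $\eps$-short Lie polynomials.
\item[(ii)] An even functional of rank at most $r$ annihilates all $\eps$-short S-polynomials.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] an even functional that annihilates a matching polynomial of degree $2m$ has rank less than $4m$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\fg_0$ be the subalgebra in (i), or the subalgebra that defines the rank of $\phi$ in (ii). Put $\fg_j=\fg$ for $j<0$, and $\fg_{j+1}=\{z\in\fg_j\mid[z,\fg]\subset\fg_j\}$ for $j\ge0$. Then $[\fg_i,\fg_j]\subset\fg_{i+j}$, and $\fg_1$ has codimension at most $r+r^2$. So a Lie monomial with at least half of its arguments in $\fg_1$ lies in $\fg_0$.

Let $Z=\fg_1$ in (i) and $Z=\fg_1\cap\ker\phi$ in (ii). In case (ii), $\phi$ kills every product of Lie monomials with at least half of its arguments in $Z$. Indeed, some factor has the same property. This factor is either an element of $Z$, or a bracket one of whose two sides lies in $\fg_0$.

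Put $s=r^2+r+1$ and $\eps=1/(2s)$, and evaluate an $\eps$-short polynomial of degree $n$ on a basis of $\fg$ that extends a basis of $Z$. If fewer than half of the arguments lie in $Z$, then some basis element is repeated more than $\eps n$ times, and the value is zero. This proves (i) and (ii).

If the rank is at least $4m$, then the form $\phi([\cdot,\cdot])$ has $m$ mutually orthogonal hyperbolic pairs in the even part or in the odd part. Substituting them according to a matching with nonzero coefficient gives (iii).
\end{proof}

\subsection{A Nullstellensatz}
A {\it pair} $(\fh,\fn)$ is an algebra $\fh$ with an ideal $\fn$. Polynomials for pairs have two sorts of variables: $x$-variables range over $\fh$, and $y$-variables range over $\fn$. In the next lemma, every Lie factor of an S-polynomial is assumed to contain a $y$-variable, so that the values lie in $\Sym(\fn)$. Using only $y$-variables, one obtains a statement about single algebras.

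\begin{lem}\label{null}
Fix a class of pairs defined by multilinear identities, a set $J$ of S-polynomials, and S-polynomials $p_1,p_2,\dots$. Suppose that for every pair $(\fh,\fn)$ in the class,
\begin{itemize}
\item[(i)] the values of $p_{j+1}$ lie in the span of the values of $p_j$;
\item[(ii)] each even functional on $\fn$ that annihilates $J$ annihilates some $p_j$.
\end{itemize}
Then there are $j$ and $N$ such that, for every pair in the class, any product of $N$ values of $p_j$ lies in the ideal of $\Sym(\fn)$ generated by the values of $J$.
\end{lem}

\begin{proof}
Take the free pair of the class on countably many generators of each sort and parity, and let $B$ be the quotient of $\Sym(\fn)$ by the values of $J$. We first show that for some $j$, all values of $p_j$ in $B$ are nilpotent. If not, then for each $j$ some homomorphism from $B$ to an extension field of $\kk$ is nonzero on a value of $p_j$. Extend scalars and take an ultraproduct. By (i), we obtain a functional over an extension field that annihilates $J$ and none of the $p_j$. Hence there are values $b_j\in B$ of the $p_j$ that all survive under one homomorphism from $B$ to a field. So if we kill the odd elements of $B$ and invert the $b_j$, we get a nonzero commutative algebra of countable dimension. By our assumption on $\kk$, it has a homomorphism to $\kk$. This contradicts (ii).

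Fix such a $j$, let $d=\deg p_j$, and choose $M$ so that the $M$th power of every value of $p_j$ on distinct generators is zero. Consider the multilinear element
\[ w=\prod_{s=1}^Np_j(z_{1s},\dots,z_{ds})\in B, \]
where the $z_{is}$ are distinct even generators of the appropriate sorts. If $N>(N'-1)^2$, every diagram with $N$ boxes has a row or column of length at least $N'$. The symmetrizers and alternators of $N'$-subsets then generate $\kk\S_N$ as a two-sided ideal, and hence as a left ideal, since they are permuted by conjugation. So they cannot all kill a nonzero vector.

Suppose $N$ is large and $w\ne0$. Apply this observation to the variables $z_{1s}$, then to the variables $z_{2s}$ with $s$ in the subset obtained, and so on. We find $M$ indices $s$ such that $w$ remains nonzero when each of the $d$ families is suitably symmetrized or alternated over these indices. But the result is a multiple of the linearization of one of the $M$th powers above. Therefore $w=0$.
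\end{proof}

\section{Minimal wild varieties}

We work in slightly greater generality than varieties. Call an ideal $J$ of $\Sym(F)$ {\it closed} if it is stable under the endomorphisms of $F$. In this section, a {\it quotient} is an algebra $B=\Sym(F)/J$ with $J$ closed. We denote its multilinear parts by $B(n)$ and call it tame or wild according to the growth of $\dim B(n)$. A diagram {\it occurs} in $B$ if it occurs in one of the $\S_n$-modules $B(n)$. Varieties correspond to the proper closed ideals that contain all products of two elements of $F$.

\begin{lem}\label{criterion}
A quotient $B$ is tame if and only if, for some $\eps>0$, no $\eps$-short diagram occurs in $B$.
\end{lem}

\begin{proof}
By the hook formula, an $\eps$-short diagram with $n$ boxes gives a module of dimension at least $n!/(2\eps n)^n\ge(2e\eps)^{-n}$. So the condition is necessary.

Suppose it holds with $\eps\le1/2$. Let $n\ge2$ and $\ell=\lceil\eps n\rceil$. The module $B(n)$ is generated by its elements that are symmetric or alternating in $x_1,\dots,x_\ell$, and each of these two subspaces has at most $\binom n\ell$ translates. By elimination, we may assume that each of $x_1,\dots,x_\ell$ either is a factor by itself or acts on one of the other $n-\ell$ variables. After symmetrizing or alternating, only the number of them in each of these $n-\ell+1$ places matters, up to sign. Hence each of the two subspaces is a sum of $\binom n\ell$ images of $B(n-\ell)$. Thus $\dim B(n)\le8^n\dim B(n-\ell)$, and induction gives $\dim B(n)\le8^{n/\eps}$.
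\end{proof}

For a diagram $\lambda$ with $n$ boxes, put $q(\lambda)=n^{-3}\sum_{(i,j)\in\lambda}(j-i)^2$. If the longest row or column of $\lambda$ has length $\ell$, then
\begin{equation}\label{qbound}
(\ell-1)^3/(3n^3)\le q(\lambda)\le(\ell/n)^2.
\end{equation}

\begin{lem}\label{halve}
There are absolute constants $n_0$ and $C$ with the following property. If a diagram $\lambda$ with $n\ge n_0$ boxes occurs in a quotient $B$, then so does a diagram $\mu$ with $n/3\le|\mu|\le2n/3$ and $q(\mu)\le q(\lambda)+Cn^{-1/6}$.
\end{lem}

Before proving the lemma, we derive from it the main result of this section.

\begin{prop}\label{minimal}
Every wild quotient has a wild quotient all of whose proper quotients are tame. In particular, every wild variety contains a minimal wild variety.
\end{prop}

\begin{proof}
Let $B$ be tame. By Lemma \ref{criterion} and \eqref{qbound}, there is $\delta>0$ such that $q(\mu)\ge2\delta$ for all large $\mu$ occurring in $B$. Let $m$ be large, and let $B'$ be a quotient with $B'(n)=B(n)$ for $n\le3m$. If $\lambda$ occurs in $B'$ and $|\lambda|\ge m$, repeated use of Lemma \ref{halve} gives a diagram $\mu$ occurring in $B'$ with $m\le|\mu|\le3m$. The errors are bounded by a geometric series, so $q(\mu)\le q(\lambda)+O(m^{-1/6})$. Since $\mu$ also occurs in $B$, we get $q(\lambda)\ge\delta$. Hence $B'$ is tame by \eqref{qbound} and Lemma \ref{criterion}.

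The union of a chain of closed ideals has the same multilinear part as one of its members in any bounded range of degrees. So if all members have wild quotients, then so does the union, and Zorn's lemma applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{halve}]
Let $b=\lceil n^{1/3}\rceil$. A {\it twig} is a Lie monomial of degree less than $b$, and a {\it core} is one of degree in $[b,2b)$. A {\it branch} is a monomial $[c,u_1,\dots,u_s]$ with a core $c$ and $s\ge0$ twigs $u_i$. Consider the multilinear expressions
\begin{equation}\label{form}
t=u_1\cdots u_s\,G(w_1,\dots,w_r),
\end{equation}
where the $u_i$ are twigs, the $w_j$ are branches, and $G$ is a product of Lie monomials. Every product of left-normed monomials has this form. Let $e_\lambda$ be the central idempotent of $\lambda$. Among the expressions with $e_\lambda t\ne0$ in $B(n)$, choose one with the fewest twigs in total, and put $v=e_\lambda t$.

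Reordering the twigs of a branch does not change $v$. Indeed, exchanging adjacent twigs $u,u'$ changes $t$ by a term in which they are replaced by $[u,u']$. This bracket is a twig or a core. In the latter case, the Leibniz rule distributes the later twigs of the branch between the old core and the new one. In both cases we get expressions \eqref{form} with fewer twigs, and $e_\lambda$ kills them.

Call a branch {\it heavy} if its degree exceeds $\sqrt n$. We partition the variables into {\it cells} of size at most $\sqrt n$. There is one cell for each factor $u_i$ in \eqref{form}, one for each branch that is not heavy, and one for each twig and each core of a heavy branch. Let $T$ be a random union of cells, each cell being taken independently with probability $1/2$.

Give the real span of the rational module $\mathbb Q\S_n\,v$ an invariant inner product with $\|v\|=1$. Given $T$, choose a diagram $\nu$ with probability equal to the squared norm of the $\nu$-component of $v$ under the symmetric group of $T$. By Jucys' theorem \cite{jucys}, the element
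\[ Z_T=\sum_{i,j,l\in T,\ j,l<i}(j\ i)(l\ i) \]
acts on this component as $|\nu|^3q(\nu)$. All but $O(n^{5/2})$ triples $(i,j,l)$ meet three different cells, and so lie in $T$ with probability $1/8$. Hence the expectation of $|\nu|^3q(\nu)$ is $n^3q(\lambda)/8+O(n^{5/2})$. The ratio $\tau=|T|/n$ has mean $1/2$ and variance $O(n^{-1/2})$. Therefore some outcome satisfies
\[ (2\tau)^3q(\nu)+100\,|\tau-1/2|\le q(\lambda)+O(n^{-1/4}). \]
Since $q\le1$, this gives $|\tau-1/2|\le1/50$ and $q(\nu)\le q(\lambda)+O(n^{-1/4})$.

Remove from $T$ the variables in cores of heavy branches, and call the result $T'$. At most $2b\sqrt n$ variables are removed. Under the symmetric group of $T'$, the vector $v$ has a nonzero component of some type $\nu'\subset\nu$. In each heavy branch, move the twigs outside $T$ next to the core, and replace the monomial that they form with the core by a new variable. Replace each other branch outside $T$ by a new variable, and delete the factors $u_i$ outside $T$. We obtain an S-polynomial $g$ in $T'$ and at most $n/b$ new variables. The reordered $t$ is recovered from $g$ by substitutions and multiplications that do not involve $T'$. So the $\nu'$-component of $g$ is nonzero in $B$, and some $\mu\supset\nu'$ with $|\mu|=\deg g$ occurs in $B$. As $\mu$ and $\nu$ differ by $O(n^{5/6})$ boxes, $\mu$ has the required properties.
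\end{proof}

\section{Identities of varieties not containing $\AN$}

In this section $\V$ is any variety that does not contain $\AN$. An {\it operator identity} of $\V$ is an element of $U(F)$ that vanishes in the adjoint representation of every algebra in $\V$.

\begin{lem}\label{opid}
$\V$ has a multilinear operator identity $a$ whose image in $U(F/F^3)$ is a matching polynomial $b$, regarded as an element of the central subalgebra $\Sym(F^2/F^3)$.
\end{lem}

\begin{proof}
Some multilinear identity of $\V$ is not in $[F^3,F^3]$. By Theorem \ref{magnus}, some multilinear operator identity has nonzero image in $U(F/F^3)$. Write this image in a PBW basis, and let $s$ be the largest number of factors of degree one in a term. If $s>0$, the commutator with a new variable has nonzero image, with $s-1$ in place of $s$. So we can arrange that $s=0$. Multiplying by a new commutator if necessary, we can also make the degree positive.
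\end{proof}

\begin{prop}\label{rho}
There is a matching polynomial $\rho$ such that, for every $\fg\in\V$, the natural surjection $\Sym(\fg)\to\gr A(\fg)$ kills all values of $\rho$.
\end{prop}

\begin{proof}
Let $\deg a=2m$, and write $a=\tilde b-t$, where $\tilde b$ is the symmetrization of $b$ and $t\in F^3U(F)$. Evaluate these on $2m$ odd free generators, and let $N=2m+1$. Then $\tilde b^N\equiv t^N$ modulo operator identities. The symbol of $\tilde b^N$ in PBW degree $mN$ is $b^N$. It is nonzero, because the brackets of two odd generators generate a polynomial ring.

Give a Lie monomial of degree $d$ the weight $\max(d-2,0)$. The weight of a bracket is at least the sum of the weights, so $t^N$ is a combination of PBW monomials of total weight $w\ge N$. Such a monomial has $s\le2m$ factors of degree one, since the generators are odd. Its number of factors is $mN+(s-w)/2<mN$. Hence we can take $\rho$ to be the linearization of $b^N$.
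\end{proof}

Lemmas \ref{rank} and \ref{null}, the latter with a constant sequence, give the following.

\begin{cor}\label{shortnil}
There is $\eps_0>0$ such that for every $\eps_0$-short S-polynomial $p$, the closed ideal generated by $p$ is nilpotent modulo the closed ideal generated by $\rho$.
\end{cor}

\begin{defn}
A {\it decorated monomial} of length $k$ is a monomial
\[ G(a_1y_1,\dots,a_ky_k), \]
where $G$ is a multilinear Lie monomial and the $a_i$ are words that together contain each of $\ad x_1,\dots,\ad x_k$ exactly once. It is {\it diagonal} if $a_i=\ad x_i$ for all $i$.
\end{defn}

\begin{prop}\label{diag}
For some $k$, the monomial $[[x_1,y_1],\dots,[x_k,y_k]]$ is equal in $\V$ to a linear combination of non-diagonal decorated monomials.
\end{prop}

\begin{proof}
Let $\mathcal J_n$ be the set of multilinear $G\in F$ for which $G([x_1,y_1],\dots,[x_n,y_n])$ is equal in $\V$ to a combination of non-diagonal decorated monomials. These spaces are stable under permutations and under bracketing with a new variable. They are also stable under substituting a bracket for a variable, as we see by replacing $y_1$ with $[y_1,[x_{n+1},y_{n+1}]]$ and using the Leibniz rule. So they are the multilinear parts of a verbal ideal $\mathcal J$.

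Take $a$ and $b$ from Lemma \ref{opid}, and name the variables so that $\prod_{i=1}^m[x_i,y_i]$ has nonzero coefficient in $b$. Eliminating the $x_i$, write
\[ a\cdot y_0=G(y_0,[x_1,y_1],\dots,[x_m,y_m])+\cdots, \]
where in each omitted term some $x_i$ acts on a variable other than $y_i$. Substituting $[x_0,y_0]$ for $y_0$ shows that $G\in\mathcal J$. Now evaluate the displayed equation in the algebra $H$ of Example \ref{heis}, with $x_i=\partial_i$, $y_i=t_i$ and $y_0$ the polynomial $1$. The left side is nonzero and the omitted terms vanish. Hence $G(y,z,\dots,z)$ is a nonzero multiple of $(\ad z)^my$. By Theorem \ref{engel}, $\mathcal J$ contains some $F^k$.
\end{proof}

\begin{cor}\label{lift}
Let $k$ be as in Proposition \ref{diag}, let $(\fh,\fn)$ be a pair with $\fh\in\V$, and let $\phi$ be a functional of finite rank on $\fn$. Then $\fh$ has a subalgebra $\fh_0$ of finite codimension such that $\phi([s_1,\dots,s_k])=0$ for all $s_i\in[\fh_0,\fn]$.
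\end{cor}

\begin{proof}
The space $E=\phi\circ A_{k-1}(\fn)$ is finite-dimensional by the PBW theorem. Let $E^\perp\subset\fn$ be its common kernel. Then $\phi$ kills every Lie monomial in $k$ elements of $\fn$ one of which lies in $E^\perp$. Let $E_0$ consist of the $\chi\in E$ whose stabilizer in $\fh$ has finite codimension, and let $\fh_0$ be the intersection of these stabilizers. It has finite codimension.

Let $Y\subset\fn$ have finite codimension. If $\chi\in E$ vanishes on $[\fh,Y]$, then $\fh\cdot\chi$ vanishes on $Y$ and is finite-dimensional. So $\chi\in E_0$, and $\chi$ vanishes on $[\fh_0,\fn]$. Therefore $[\fh_0,\fn]\subset[\fh,Y]+E^\perp$.

Suppose $\phi([s_1,\dots,s_k])\ne0$. By this inclusion we can replace $s_1,s_2,\dots$ in turn by elements $[h_i,y_i]$, keeping the value nonzero, so that
\[ y_i\in E^\perp\quad\text{and}\quad[h_l,y_i]\in E^\perp\ \text{ for all }l<i. \]
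In a non-diagonal decorated monomial, some $a_i$ is either empty or equal to $\ad x_l$ with $l<i$. So $\phi$ kills its value at these elements. This contradicts Proposition \ref{diag}.
\end{proof}

\section{A minimal counterexample}

Suppose that (b) does not imply (a). By Proposition \ref{minimal}, there is a wild variety $\V$, not containing $\AN$, all of whose proper subvarieties are tame. We fix $\V$ until the end of Section 7, and denote by $L$ its free algebra of countable rank. A {\it nonzero polynomial} will mean a nonzero element of some $P_n(\V)$, and verbal ideals are taken in $L$.

By Lemma \ref{criterion}, there are nonzero $\eps$-short polynomials for every $\eps$, and each nonzero verbal ideal contains all of them when $\eps$ is small. So we can choose nonzero polynomials $f_1,f_2,\dots$ such that $f_j$ is $(\eps_0/j)$-short and the verbal ideals $I_j$ generated by the $f_j$ decrease. Every nonzero verbal ideal contains some $I_j$. By Proposition \ref{rho} and Corollary \ref{shortnil}, there is $N_0$ such that
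\begin{equation}\label{drop}
\ad w_1\cdots\ad w_{N_0}\in A_{N_0-1}(L)\quad\text{for all }w_i\in I_1.
\end{equation}
When the $w_i$ are multilinear in disjoint variables, we may take the multilinear component of this relation and evaluate it in any algebra of $\V$.

\begin{lem}\label{prime}
If $I$ and $I'$ are nonzero verbal ideals, then $[I,I']\ne0$.
\end{lem}

\begin{proof}
We use the fact that a tensor product of finitely many multigraded spaces with exponentially bounded multilinear parts again has this property.

We have $I\cap I'\ne0$, since otherwise $L$ embeds in $L/I\oplus L/I'$. If $[I,I']=0$, there is thus a nonzero abelian verbal ideal $M$, generated by one multilinear polynomial $g$ of degree $d\ge2$. The algebra $\bar L=L/M$ is tame.

Let $B$ be the quotient of $\Sym(\bar L)$ by the values of $\rho$. We claim that $B$ is tame. Otherwise, let $B'$ be a quotient of $B$ given by Proposition \ref{minimal}. It contains a nonzero $\eps_0$-short element $p$. The closed ideal $Q$ generated by $p$ is nilpotent by Corollary \ref{shortnil}, and $B'/Q$ is tame. Each $Q^i/Q^{i+1}$ is an image of $(B'/Q)\otimes\bar L^{\otimes i\deg p}$. So $B'$ is tame, which proves the claim.

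Choose multihomogeneous lifts to $L$ of a basis of $\bar L$. A value of $g$ with an argument $w\in M$ lies in the $\bar L$-submodule generated by $w$. By induction on the degree, the $\bar L$-module $M$ is generated by the values of $g$ on the lifts. By Proposition \ref{rho}, the associated graded algebra of the image of $U(\bar L)$ in $\operatorname{End}M$ is an image of $B$. So the multilinear parts of $M$ are no larger than those of $B\otimes\bar L^{\otimes d}$. Hence $\V$ is tame, a contradiction.
\end{proof}

\begin{defn}
Let $\fm$ be an algebra. A tensor in $\fm^{\otimes m}$ is {\it invisible} if it is killed by every map $w_1\otimes\dots\otimes w_m\mapsto G(a_1w_1,\dots,a_mw_m)$, where $G$ is a multilinear Lie monomial and $a_i\in A(\fm)$.
\end{defn}

\begin{lem}\label{invisible}
If the ideal of $\Sym(\fm)$ generated by the images of the invisible tensors contains $\Sym^N(\fm)$ for some $N$, then $\fm$ is nilpotent.
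\end{lem}

\begin{proof}
For fixed $w_0$, the expression $\sum_\sigma[w_0,w_{\sigma(1)},\dots,w_{\sigma(N)}]$ defines a linear map on $\Sym^N(\fm)$. By elimination, it kills all multiples of invisible tensors. So it is zero, and Theorem \ref{engel} applies.
\end{proof}

\begin{prop}\label{perfect}
Let $(\fh,\fm)$ be a pair with $\fh\in\V$. Suppose that some nonzero polynomial vanishes on $\fm$, and that $\fm=[\fm,\fm]=[I_j(\fh),\fm]$ for all $j$. Then $\fm=0$.
\end{prop}

\begin{proof}
We first show that the values of any matching polynomial $\rho'$ generate an ideal of $\Sym(\fm)$ containing some $\Sym^N(\fm)$. Let
\[ p_j=[[f_j(x^1),y_1],\dots,[f_j(x^k),y_k]], \]
where $k$ is as in Proposition \ref{diag} and the $x^i$ are disjoint tuples of variables. Consider any pair whose ambient algebra is in $\V$. An even functional on its ideal that annihilates $\rho'$ has finite rank. By Corollary \ref{lift} and Lemma \ref{rank}(i), it annihilates some $p_j$. Since the values of each $p_j$ span $\fm$, Lemma \ref{null} proves our assertion.

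Taking $\rho'=\rho$, we get $A(\fm)=A_N(\fm)$ for some $N$. The algebra $\fm$ lies in a proper subvariety $\mathbf W$ of $\V$, which is tame. So for large $m$ there is an irreducible $\S_m$-module whose dimension exceeds $c_n(\mathbf W)$ for all $n\le(N+2)m$. Let $\sum\alpha_\sigma\sigma$ be its central idempotent, and put
\[ R=\sum_{\sigma\in\S_m}\alpha_\sigma\,[y_1,z_{\sigma(1)}]\otimes\dots\otimes[y_m,z_{\sigma(m)}]. \]
Apply to each tensor factor a word of length at most $N$ in the adjoint operators of new variables, and then apply a Lie monomial $G$. The result has degree at most $(N+2)m$ and lies in the image of the idempotent. It is therefore zero in $\mathbf W$. Hence all values of $R$ on $\fm$ are invisible.

The image of $R$ in $\Sym(F)$ is a matching polynomial. By the first paragraph and Lemma \ref{invisible}, $\fm$ is nilpotent. Since $\fm=[\fm,\fm]$, it is zero.
\end{proof}

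\begin{cor}\label{tower}
For every nonzero polynomial $u$ there is $t$ with the following property. If $(\fh,\fn)$ is a pair, $\fh\in\V$, and $u$ vanishes on $\fn$, then the series
\[ \fn_0=\fn,\qquad\fn_{i+1}=[I_t(\fh),\fn_i]^2 \]
has $\fn_t=0$.
\end{cor}

\begin{proof}
Form a direct system of copies of the free pair of this class, on countably many even generators of each sort. Let the $j$th map send each $x$-generator to an $x$-generator and each $y$-generator to an element
\[ [[f_j(x'),y'],[f_j(x''),y'']], \]
where no generator is used twice. The direct limit satisfies the hypotheses of Proposition \ref{perfect}, so its ideal is zero. Hence the image of a $y$-generator becomes zero after some number $t$ of steps. This image is a multilinear polynomial, and the span of its values on $(\fh,\fn)$ contains $\fn_t$.
\end{proof}

\begin{cor}\label{compose}
If $f$ and $g$ are nonzero polynomials, then so is
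\[ g\circ f=g(f(x^1),\dots,f(x^d)), \]
where the tuples $x^i$ are disjoint.
\end{cor}

\begin{proof}
Otherwise $g$ vanishes on the verbal ideal $\fn$ generated by $f$. By Lemma \ref{prime}, the series of Corollary \ref{tower} for $(L,\fn)$ never reaches zero, a contradiction.
\end{proof}

\begin{defn}
An algebra $\fg\in\V$ is {\it full} if $I(\fg)=\fg$ for every nonzero verbal ideal $I$.
\end{defn}

Nonzero full algebras exist. Indeed, take the direct limit of copies of $L$, where the $j$th map sends the generators to values of $f_j$ on disjoint tuples of generators. It is full, and it is nonzero by Corollary \ref{compose}.

\begin{cor}\label{nilp}
For every nonzero polynomial $u$ there are a nonzero verbal ideal $I$ and an integer $k$ such that $[I(\fh),\fn]^k=0$ whenever $\fh\in\V$ and $u$ vanishes on the ideal $\fn$ of $\fh$.
\end{cor}

\begin{proof}
First suppose that $\fh$ is full and $\fn=[\fh,\fn]$. We show that $\fn$ is nilpotent. Put $\fn^0=\fh$. For $d\ge0$, the space $\fn^d$ is spanned by the elements $[f_1(x),y_1,\dots,y_d]$ with $y_i\in\fn$. Hence, by the multilinear form of \eqref{drop}, a product of $s\ge N_0$ operators $\ad w_i$ with $w_i\in\fn^{d_i}$ is a sum of shorter products of this kind with the same total $\sum d_i$. Repeating this, we see that a product of $cN_0$ operators from $\ad\fn$ is a sum of products that contain an operator from $\ad\fn^{c+1}$.

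Consider the series of Corollary \ref{tower}, and suppose that $\fn^c\subset\fn_i$. The ideal $\fb=[\fh,\fn_i]$ contains $\fn^{c+1}$, so $\fn^{c+1}$ acts trivially on $\fb/\fb^2$. Therefore $\fn^{c+1+cN_0}\subset\fb^2=\fn_{i+1}$. By induction every $\fn_i$ contains a power of $\fn$, and $\fn$ is nilpotent.

Now form a direct system of copies of the free pair of the class, where the $j$th map is given on generators by $x\mapsto f_j(x')$ and $y\mapsto[f_j(x''),y']$, with no generator used twice. Its limit is of the kind just considered. Hence some $[y_1,\dots,y_k]$ becomes zero after finitely many steps, say $t$. After these steps, each $y_i$ has become an element $\ad g_1\cdots\ad g_t\,y$, where $g_j=f_j\circ\dots\circ f_t$ is nonzero by Corollary \ref{compose}. Let $I'$ be the intersection of the verbal ideals generated by $g_1,\dots,g_t$. Then $I=(I')^t$ is nonzero by Lemma \ref{prime}, and it has the required property.
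\end{proof}

\section{A tensor identity}

For a set $S$ of variables, let $P_S$ be the space of multilinear polynomials of $\V$ in these variables.

\begin{defn}
A {\it tensor identity} of an algebra $\fg\in\V$ is a nonzero element
\[ R=\sum_SR_S\in\bigoplus_SP_S\otimes P_{S^c} \]
all of whose values in $\fg\otimes\fg$ are zero. Here $n\ge1$ is fixed, and $S$ runs over the $n$-subsets of a set of $2n$ variables.
\end{defn}

Given $R$, we fix $S$ with $R_S\ne0$ and write $R_S=\sum_iu_i\otimes v_i$, where the $u_i$ are linearly independent and so are the $v_i$.

\begin{lem}\label{ideal}
Let $\fg$ be an algebra over $\kk$, or over an extension field, with the tensor identity $R$. If no nontrivial linear combination of the $v_i$ vanishes on an ideal $\fb$ of $\fg$, then $\fb$ contains all values of $u_1$.
\end{lem}

\begin{proof}
Substitute arbitrary elements $c$ for the variables in $S$ and elements $z$ of $\fb$ for the others. For $S'\ne S$, the left factors of $R_{S'}$ lie in $\fb$. Hence $\sum_iu_i(c)\otimes v_i(z)=0$ in $(\fg/\fb)\otimes\fg$ for all $z$. So every $u_i(c)$ lies in $\fb$.
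\end{proof}

\begin{prop}\label{tensor}
Some nonzero full algebra has a tensor identity.
\end{prop}

\begin{proof}
For $0\le i,j<N_0$, let $a_i$ and $b_j$ be words of lengths $i$ and $j$ in the adjoint operators of distinct new variables. Consider the linear map
\[ \bigoplus_SP_S\otimes P_{S^c}\to\bigoplus_{i,j}P_{2n+i+j}(\V),\qquad w\otimes w'\mapsto([a_iw,b_jw'])_{i,j}. \]
Suppose it is injective for all $n$. Put $\gamma_n=c_n(\V)/n!$. Since $c_{s+1}(\V)\le(s+1)c_s(\V)$, we get
\[ \gamma_n^2\le N_0^2\,(2n+2N_0)^{2N_0}\,\gamma_{2n}. \]
Then $n^{-1}\log\gamma_n$ is bounded below as $n$ runs through the powers of two, contrary to Theorem \ref{entire}. So for some $n$ the kernel contains an element $R\ne0$.

Let $J$ consist of the images in the symmetric algebra of all $(a\otimes b)R$, where $a$ and $b$ are words of any length in the adjoint operators of distinct new variables. Let $\fm$ be a nonzero full algebra. By \eqref{drop} we have $A(\fm)=A_{N_0-1}(\fm)$, so the values of $(a\otimes b)R$ on $\fm$ are invisible. Since $\fm$ is not nilpotent, Lemma \ref{invisible} shows that the conclusion of Lemma \ref{null} fails for $J$ and $p_j=f_j$. Hence some algebra in $\V$ has an even functional $\phi$ that annihilates $J$ and none of the $f_j$.

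Let $\fg'$ be the quotient of this algebra by the largest ideal in $\ker\phi$. The functionals $\phi\circ a$ with $a\in A(\fg')$ separate the points of $\fg'$, so $R$ is a tensor identity of $\fg'$. No nonzero polynomial vanishes on $\fg'$. By Corollary \ref{compose}, the same is true of $I(\fg')$ for each nonzero verbal ideal $I$. Let $\fg\ne0$ be the span of the values of $u_1$ on $\fg'$. By Lemma \ref{ideal}, $\fg\subset I(\fg')$ for every such $I$. Applying this to the verbal ideals generated by the polynomials $f\circ u_1$, we see that $\fg$ is full.
\end{proof}

We now fix a nonzero full algebra $\fg$ and a tensor identity $R$ of $\fg$, chosen together so that $R$ has as few nonzero components $R_S$ as possible. The polynomials $u_i$ and $v_i$ refer to this $R$.

\begin{lem}\label{structure}
\begin{itemize}
\item[(i)] There is a nonzero polynomial $u$ that is given on $\fg$ by a finite sum
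\begin{equation}\label{split}
u(x)=\sum_r\alpha_r(x_{T_r})\,\beta_r(x_{T_r^c}),
\end{equation}
where each $T_r$ is a nonempty set of variables, $\alpha_r$ is a multilinear form, and $\beta_r$ is a multilinear map to $\fg$.
\item[(ii)] $\fg$ is spanned by the images of the operators of finite rank in $A(\fg)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Choose elements $c$ and a functional $\chi$ with $\chi(v_1(c))\ne0$. Substitute $c$ for the variables outside $S$ in $R$, and apply $\chi$ to the right factor. The component $R_S$ gives $u=\sum_i\chi(v_i(c))u_i\ne0$. In every other component, the right factor contains a variable from $S$. This gives \eqref{split}.

(ii) The images span an ideal $\fb$. No nonzero polynomial vanishes on $\fg$, so $R$ has at least two components. Hence for some variable $z$ we have $R=R'+R''$, where $R'\ne0$ consists of the components with $z$ on the left, and $R''\ne0$. Fix the other variables and apply a functional to the right factor. Then $R'$ becomes an operator in $A(\fg)$ applied to $z$. Its image lies in the span of the finitely many left factors of $R''$, so it has finite rank. Therefore the values of $R'$ lie in $\fb\otimes\fg$, and $R'$ is a tensor identity of the full algebra $\fg/\fb$. By our choice of $R$, we have $\fg/\fb=0$.
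\end{proof}

\section{The proof of Theorem \ref{main1}}

We first produce bilinear forms of infinite rank, and then use them to construct the functional described in the introduction.

\subsection{Forms of infinite rank}
The next lemma rests on an argument of Flanders \cite{flanders}; the case of three factors is essentially an inequality in \cite{bclsz}.

\begin{lem}\label{slices}
Let $\Omega(x_1,\dots,x_d;x_1',\dots,x_d')$ be a multilinear form. Suppose that for all $i$ and $j$, the bilinear forms in $(x_i,x_j')$ obtained by fixing the other variables have bounded rank. Then $\Omega$ has finite rank as a bilinear form in $x_1\otimes\dots\otimes x_d$ and $x_1'\otimes\dots\otimes x_d'$.
\end{lem}

\begin{proof}
Let $\omega$ be a trilinear form on $X\times Y\times Z$. Suppose that $\omega(\cdot,\cdot,z)$ has rank at most $r$ for all $z$, and $\omega(\cdot,y,\cdot)$ has rank at most $r'$ for $y$ in a spanning set of $Y$. We claim that $\omega$ has rank at most $r+rr'$ on $X\times(Y\otimes Z)$.

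Choose $z_0$ so that $\omega(\cdot,\cdot,z_0)$ has maximal rank, and let $X_0$ and $Y_0$ be its kernels. Then $\omega(X_0,Y_0,Z)=0$, since otherwise some $z_0+tz$ would give a larger rank. At most $r$ elements $y_i$ of the spanning set span $Y/Y_0$. The $x\in X_0$ with $\omega(x,y_i,\cdot)=0$ for all $i$ form a subspace of codimension at most $r+rr'$, on which $\omega$ vanishes. This proves the claim.

For each $i$, use the claim to combine $x_1',\dots,x_d'$ one at a time, with $x_i$ in the role of $X$. Then combine $x_1,\dots,x_d$ in the same way, with $x_1'\otimes\dots\otimes x_d'$ in the role of $X$.
\end{proof}

Let $\hat\fg$ be a nonprincipal ultrapower of $\fg$. It is an algebra over the corresponding ultrapower $K$ of $\kk$. The identities of $\V$, the tensor identity $R$ and the decomposition \eqref{split} all carry over to $\hat\fg$. Let $\fa$ be the ideal of $\hat\fg$ generated by $\fg$. Then $\fa\subset I(\hat\fg)$ for every nonzero verbal ideal $I$. Since $\fa\supset K\otimes\fg$, Lemma \ref{ideal} shows that $\fa$ contains all values of $u_1$ on $\hat\fg$.

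\begin{lem}\label{infinite}
If $\chi$ is a $K$-linear functional on $\hat\fg$ with $\chi(\fa)\ne0$, then for some $m_1,\dots,m_4\in\fa$ the bilinear form
\begin{equation}\label{bil}
(x,x')\mapsto\chi\big(\big[[m_1,[m_2,x]],\,[m_3,[m_4,x']]\big]\big)
\end{equation}
has infinite rank.
\end{lem}

\begin{proof}
First let $\phi$ be a nonzero functional on $\fg$. We claim that the corresponding forms on $\fg$ have unbounded rank as the $m_i$ range over the values of $u_1$. Suppose not, and put $g=[u_1(x^1),u_1(x^2),u_1(x^3)]$. As a function of any one of its variables, $g$ is a sum of at most two operators $\ad m_1\ad m_2\,a$, where $m_1,m_2$ are values of $u_1$ and $a\in A(\fg)$. So Lemma \ref{slices} applies to $\phi([g(x),g(x')])$. The values of $g$ span $\fg$, and hence $\phi$ has finite rank. By Lemma \ref{rank}(i), a full algebra has no proper subalgebra of finite codimension. Thus $\phi$ vanishes on $[\fg,\fg]=\fg$, a contradiction.

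Let $\mathcal I$ be the ideal of $A(\hat\fg)$ generated by $\ad\fa$. Call $\chi$ {\it small} if $\chi([ax,a'x'])$ has finite rank for all $a,a'\in\mathcal I^2$. Since $\mathcal I^2$ is spanned by $(\ad\fa)(\ad\fa)A(\hat\fg)$, this is equivalent to all the forms \eqref{bil} having finite rank. By the Leibniz rule, if $\chi$ is small then so is $\chi\circ b$ for every $b\in A(\hat\fg)$.

Suppose that $\chi$ is small and $\chi(\fa)\ne0$. By Lemma \ref{structure}(ii), there are $b\in A(\hat\fg)$ and an operator $p\in A(\fg)$ of finite rank with $\chi\circ b\circ p\ne0$. This small functional is a $K$-linear combination of the ultrapowers of finitely many functionals on $\fg$. It is therefore the ultraproduct of a sequence of nonzero functionals $\phi_n$ on $\fg$. By the claim, we can choose for each $n$ four values of $u_1$ for which the form attached to $\phi_n$ has rank at least $n$. They define four values of $u_1$ on $\hat\fg$, which lie in $\fa$ and give a form of infinite rank. This is a contradiction.
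\end{proof}

\subsection{A functional with small support}
By a {\it contraction} we mean a $K$-linear functional $T$ on the space of bilinear forms in two variables $(x,x')$ on $\hat\fg$ that vanishes on the forms of finite rank. Every form of infinite rank has nonzero image under some contraction. We apply a contraction to a multilinear form by fixing the remaining variables.

\begin{lem}\label{chain}
For every $n$ there are a functional $\psi$ on $\hat\fg$, contractions $T_i$ in disjoint pairs of variables $(x_i,x_i')$, and elements $p_0,m,m_i,m_i',m_i''\in\fa$, for $1\le i\le n$, with the following property. Put
\[ p_i=[m_i,x_i],\quad q_i=[m_i',[m_i'',x_i']],\quad e_i=[q_i,p_{i-1}],\quad e_{n+1}=[m,p_n]. \]
Then $T_n\cdots T_1\,\psi(\ad e_1\cdots\ad e_n\,e_{n+1})\ne0$.
\end{lem}

\begin{proof}
For $n=0$ this holds because $[\fa,\fa]\ne0$. Given the data for $n$, the functional
\[ \chi(z)=T_n\cdots T_1\,\psi(\ad e_1\cdots\ad e_n\,[z,p_n]) \]
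is nonzero on $\fa$. By Lemma \ref{infinite}, $\chi([w,w'])$ has infinite rank for suitable expressions $w$ and $w'$ of the shape appearing in \eqref{bil}. We have
\[ [[w,w'],p_n]=\pm[[w',p_n],w]\pm[[w,p_n],w'], \]
so one of these two terms contributes a form of infinite rank. By symmetry we may assume it is the first. Put $q_{n+1}=w'$, write $w=[m,p_{n+1}]$ with a new $m$, and let $T_{n+1}$ be a contraction that is nonzero on this form.
\end{proof}

Note that $x_i'$ occurs only in $e_i$ and $x_i$ occurs only in $e_{i+1}$. Since $\hat\fg\in\V$, the formula
\[ \Psi(G)=T_n\cdots T_1\,\psi(G(e_1,\dots,e_{n+1})) \]
defines a nonzero linear map $\Psi:P_{n+1}(\V)\to K$. Let $u$ be as in Lemma \ref{structure}(i), and let $I$ and $k$ be given for this $u$ by Corollary \ref{nilp}. They do not depend on $n$.

\begin{lem}\label{support}
Let $\sigma\in\S_{n+1}$. Then $\Psi([z_{\sigma(1)},\dots,z_{\sigma(n+1)}])=0$ unless each of the sets $\{\sigma(1),\dots,\sigma(j)\}$ is a union of at most $k$ intervals of integers.
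\end{lem}

\begin{proof}
Suppose that $D=\{\sigma(1),\dots,\sigma(j)\}$ is not such a union. Then there are $k$ indices $i\le n$ with $i\in D$ and $i+1\notin D$. Call the corresponding variables $x_i'$ {\it open}. Each of them occurs in $w=[e_{\sigma(1)},\dots,e_{\sigma(j)}]$, while its partner $x_i$ does not.

Write each $m_i''$ as a sum of values of multilinear polynomials in $I$, and regard all constants as new variables. Then $w$ is a sum of values of multilinear elements of $[I,\fn]^k$, where $\fn$ is the ideal of $L$ generated by the open variables. The values of $u$ on $\fn$ span an ideal of $L$. By Corollary \ref{nilp}, applied modulo this ideal, it contains $[I,\fn]^k$. Hence $w$ is a finite linear combination of expressions $u(w_1,\dots,w_d)$, where the $w_l$ are monomials in disjoint variables and each contains an open variable.

Now apply \eqref{split}. The form $\psi([e_{\sigma(1)},\dots,e_{\sigma(n+1)}])$ becomes a finite sum of products $\alpha\beta$ of two multilinear forms in complementary sets of variables. Here $\alpha$ involves an open variable, and only variables that occur in $w$. So for some $i$, the variables $x_i$ and $x_i'$ belong to different factors. Take the least such $i$. Each of $T_1,\dots,T_{i-1}$ acts on one factor only, so after applying them we still have a product that separates $x_i$ from $x_i'$. As a form in $(x_i,x_i')$ it has rank at most one, and $T_i$ kills it.
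\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Example \ref{heis}, it remains to obtain a contradiction from the variety $\V$ fixed in Section 5. We count the permutations allowed by Lemma \ref{support} as in the insertion encoding \cite{alr}. Suppose $\{\sigma(1),\dots,\sigma(j)\}$ consists of $r\le k$ maximal intervals. The next entry starts a new interval in one of $r+1$ gaps, extends an interval in one of $2r$ ways, or joins two intervals in one of $r-1$ ways. These choices determine the relative order of all the entries, and hence $\sigma$. So at most $(4k)^n$ permutations are allowed.

Thus $\sigma\mapsto\Psi([z_{\sigma(1)},\dots,z_{\sigma(n+1)}])$ is a nonzero function on $\S_{n+1}$ whose support has at most $(4k)^n$ elements. Its left translates also come from linear maps $P_{n+1}(\V)\to K$, so they span a $K$-space of dimension at most $c_{n+1}(\V)$. Choose a basis of this space consisting of translates. Their supports cover $\S_{n+1}$, and therefore
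\[ c_{n+1}(\V)\ge\frac{(n+1)!}{(4k)^n}\quad\text{for all }n. \]
Since $\V$ does not contain $\AN$, it satisfies a nontrivial identity. This contradicts Theorem \ref{entire}.
\end{proof}

\section{Further discussion and questions}

Theorem \ref{main1} says that the wild varieties have a least element. In particular, there is a sharp gap in the possible growth of codimensions.

\begin{cor}
$\AN$ is the only wild variety all of whose proper subvarieties are tame. Every variety $\V$ either is tame or satisfies $c_n(\V)\ge c_n(\AN)$ for all $n$. In the latter case $c_{2m+1}(\V)\ge m!$ for all $m$.
\end{cor}

The identities of $\AN$ form the ideal $[F^3,F^3]$, so tameness can also be read off from the defining identities.

\begin{cor}
A set of identities defines a tame variety if and only if one of them does so by itself, and this happens exactly when it does not lie in $[F^3,F^3]$. In particular, it is decidable whether a finite set of identities with rational coefficients defines a tame variety.
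\end{cor}

Because we argue through a minimal counterexample, our proof gives no explicit base for the exponential bound.

\begin{ques}
How large can $\limsup c_n(\V)^{1/n}$ be if $\V$ satisfies an identity of degree $d$ that fails in $\AN$? What is its value for the variety defined by a standard identity?
\end{ques}

We used characteristic zero in the representation theory of $\S_n$ and in Theorem \ref{engel}.

\begin{ques}
Does Theorem \ref{main2} hold over fields of positive characteristic?
\end{ques}

\begin{thebibliography}{99}

\bibitem{alr} M. H. Albert, S. Linton and N. Ru\v{s}kuc, \emph{The insertion encoding of permutations}, Electron. J. Combin. \textbf{12} (2005), R47.

\bibitem{bclsz} J. Bri\"et, M. Christandl, I. Leigh, A. Shpilka and J. Zuiddam, \emph{Discreteness of asymptotic tensor ranks}, arXiv:2306.01718.

\bibitem{dpwz} V. Dotsenko, A. Petukhov, H. Wang and B. Zhang, \emph{Lie and weak identities of polynomial vector fields on the line}, arXiv:2612.49046.

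\bibitem{farkas} D. R. Farkas, \emph{Poisson polynomial identities}, Comm. Algebra \textbf{26} (1998), 401--416.

\bibitem{flanders} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{gz} A. Giambruno and M. Zaicev, \emph{Polynomial identities and asymptotic methods}, Math. Surveys Monogr., vol. 122, Amer. Math. Soc., 2005.

\bibitem{gri} A. N. Grishkov, \emph{On growth of varieties of Lie algebras}, Mat. Zametki \textbf{44} (1988), 51--54.

\bibitem{jucys} A.-A. A. Jucys, \emph{Symmetric polynomials and the center of the symmetric group ring}, Rep. Math. Phys. \textbf{5} (1974), 107--112.

\bibitem{kemer} A. R. Kemer, \emph{Ideals of identities of associative algebras}, Transl. Math. Monogr., vol. 87, Amer. Math. Soc., 1991.

\bibitem{mis} S. P. Mishchenko, \emph{Growth in varieties of Lie algebras}, Russian Math. Surveys \textbf{45} (1990), no. 6, 27--52.

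\bibitem{pet99} V. M. Petrogradsky, \emph{On numerical characteristics of subvarieties for three varieties of Lie algebras}, Sb. Math. \textbf{190} (1999), 887--902.

\bibitem{pet22} V. M. Petrogradsky, \emph{Schreier's type formulae and two scales for growth of Lie algebras and groups}, arXiv:2202.01939.

\bibitem{raz} Yu. P. Razmyslov, \emph{Identities of algebras and their representations}, Transl. Math. Monogr., vol. 138, Amer. Math. Soc., 1994.

\bibitem{regev} A. Regev, \emph{Existence of identities in $A\otimes B$}, Israel J. Math. \textbf{11} (1972), 131--152.

\bibitem{shm} A. L. Shmelkin, \emph{Wreath products of Lie algebras and their application in the theory of groups}, Trudy Moskov. Mat. Obshch. \textbf{29} (1973), 247--260.

\bibitem{vol} I. B. Volichenko, \emph{Varieties of Lie algebras with identity $[[X_1,X_2,X_3],[X_4,X_5,X_6]]=0$ over a field of characteristic zero}, Sibirsk. Mat. Zh. \textbf{25} (1984), no. 3, 40--54.

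\bibitem{zel} E. I. Zelmanov, \emph{Engel Lie algebras}, Siberian Math. J. \textbf{29} (1988), 777--781.

\end{thebibliography}
\end{document}
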